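\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{\textbf{Ordering of the Potts model on random regular graphs\\ on logarithmic time-scales}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Glauber dynamics for the ferromagnetic Potts model with $q\ge 3$ colours on a random $d$-regular graph with $n$ vertices. At low temperature, earlier work gives rapid convergence to a phase when one colour starts with a macroscopic lead. We show that no lead is needed. For all large $d$, and all inverse temperatures $\beta\le c/\sqrt d$ apart from at most $q$ values, the dynamics started from any colouring is close in total variation to a mixture of at most $q+1$ phases after time $O(\log n)$. In particular, from a uniformly random colouring it mixes in time $\Theta(\log n)$ when $\beta>\log(1+q/(d-2))$ in this range, whereas just below this threshold it needs exponential time. The proof shows that each unstable fixed point delays the process only for a logarithmic time window.
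\end{abstract}

\textbf{Key words}: Potts model; Glauber dynamics; phase ordering; random regular graphs; unstable fixed points.

\section{Introduction}

This paper is about how a spin system chooses a phase after it is suddenly cooled. The physical prediction \cite{Bray} is that the small fluctuations of a disordered initial state are amplified until one phase dominates, and that equilibrium within that phase then follows quickly. If so, the exponential mixing times found at low temperature say little about what is seen from a random start. The prediction is hard to verify, because most tools for mixing times treat the worst initial state, and most of the others need monotonicity. We consider the Potts model, which is not monotone.

Fix $q\ge3$ and let $G$ be a $d$-regular graph on $n$ vertices. The Potts measure at inverse temperature $\beta>0$ gives a colouring $\sigma\in\{1,\dots,q\}^n$ the probability
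\[
\pi(\sigma)\propto\exp\Big(\beta\sum_{uv\in E(G)}\one\{\sigma_u=\sigma_v\}\Big).
\]
In the Glauber dynamics $(X_t)_{t\ge0}$, each vertex resamples its colour at rate one from $\pi$ conditioned on the other colours. A unit of time is therefore about $n$ updates. The \emph{colour profile} $m(\sigma)\in\R^q$ lists the proportions of the $q$ colours, and we put $m^0=(1/q,\dots,1/q)$. On the random $d$-regular graph there are three thresholds $\beta_u<\beta_c<\beta_h$, all of order $1/d$, given by
\[
e^{\beta_u}=1+\inf_{z>1}\frac{(z-1)(z^{d-1}+q-1)}{z^{d-1}-z},\qquad
e^{\beta_c}=\frac{q-2}{(q-1)^{1-2/d}-1},\qquad
e^{\beta_h}=1+\frac{q}{d-2}.
\]
Ordered phases appear at $\beta_u$ and become dominant at $\beta_c$. The disordered phase survives until $\beta_h$.

\subsection{Previous work}

On the complete graph the colour profile is itself a Markov chain. Cuff, Ding, Louidor, Lubetzky, Peres and Sly \cite{CDLLPS} found its mixing time. Blanca, Gheissari and Zhang \cite{BGZ} determined which product initial laws give fast mixing at low temperature, by analysing the escape from saddle points.

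On random regular graphs the equilibrium picture is due to Galanis, \v Stefankovi\v c, Vigoda and Yang \cite{GSVY}. Coja-Oghlan, Galanis, Goldberg, Ravelomanana, \v Stefankovi\v c and Vigoda \cite{CGGRSV} showed that the disordered phase is metastable for $\beta<\beta_h$ and that the ordered phases are metastable for $\beta>\beta_u$. The worst-case mixing time is therefore exponential for $\beta>\beta_u$. Blanca, Gheissari, Park and Zhang \cite{BGPZ} proved fast mixing for all $\beta<\beta_u$.

The closest result to ours is that of Gheissari, Sly and Sohn \cite{GSS}. For $d\ge7$ and $\beta\gtrsim\log(qd)/d$, they show that Potts dynamics reaches an ordered phase in time $O(\log n)$, provided that one colour initially leads by $\varepsilon_0n$ vertices, where $\varepsilon_0\asymp\max\{d^{-1/2},(\beta d)^{-1}\}$. See also the subsequent improvement by Li and Sly \cite{LS}. More is known for the Ising model, $q=2$. Convergence within a phase is treated in \cite{GhSi,PS,GSt}, and Gheissari, Perkins and Yap \cite{GPY} prove polynomial mixing from spin-flip symmetric initial laws at inverse temperatures up to a constant times $d^{-1/2}$. For $q\ge3$ and $\beta>\beta_h$, we know of no polynomial bound on these graphs from a uniformly random start, which is the case that the physical prediction concerns.

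Escape from an unstable point was analysed by Liddle and Turner \cite{LT} for a planar growth model. They study a process that follows an ordinary differential equation up to small noise, and they pull it back along the flow. At an unstable fixed point the flow expands exponentially. Fluctuations of central limit size therefore become macroscopic within a logarithmic time, after which the process is carried to a stable point. For diffusions, the logarithmic exit time goes back to Kifer \cite{Kif}.

\subsection{Overview of the main results and their interpretation}

The \emph{phases} are disjoint sets $\Omega_j$, each defined by requiring $m(\sigma)$ to lie in a small ball. There is a disordered phase $\Omega_0$, centred at $m^0$, when $\beta<\beta_h$. There are ordered phases $\Omega_1,\dots,\Omega_q$ when $\beta>\beta_u$, and in $\Omega_i$ the most frequent colour is $i$. We write $\pi_j=\pi(\cdot\mid\Omega_j)$. The first result is proved below as Theorem \ref{thm:main}.

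\begin{theorem*}
For each $q\ge3$ there are $d_0$ and $c_0>0$ such that for each $d\ge d_0$ there is a set $\mathcal B\subset(0,\beta_h]$ of at most $q$ values with the following property. Let $0<\beta\le c_0/\sqrt d$ with $\beta\notin\mathcal B$, and let $\gamma>0$. There is a constant $C$ such that, with probability tending to one over the random $d$-regular graph,
\[
\max_\sigma\Big\|\PP_\sigma(X_t\in\cdot)-\sum_j\PP_\sigma(X_t\in\Omega_j)\,\pi_j\Big\|_{\rm TV}\le n^{-\gamma}\qquad\text{for all }t\ge C\log n .
\]
\end{theorem*}

So in this range the phases are the only obstacle to fast mixing, even for an adversarial start. The next result, Corollary \ref{cor:uniform} below, concerns the sudden cooling itself.

\begin{theorem*}
Under the same assumptions, start from a uniformly random colouring. The time needed to approach $\pi$ in total variation is $O(\log n)$ if $\beta<\beta_c$, is $e^{\Omega(n)}$ if $\beta_c<\beta<\beta_h$, and is $\Theta(\log n)$ if $\beta>\beta_h$.
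\end{theorem*}

For $\beta>\beta_h$ the process may be held up by a tie between any set of two or more colours. There are $2^q-q-1$ such unstable points, and a trajectory may pass near several of them in turn. Each one resembles the unstable point in \cite{LT}. The difficulty here is that, when $d$ is fixed, the colour profile does not satisfy a closed equation. The error in the mean-field equation does not vanish with $n$, while the fluctuations that have to be amplified are of size $n^{-1/2}$.

We therefore analyse an auxiliary diffusion in $\R^q$, whose potential $F$ is the exact free energy of a smoothed colour profile. We then transfer the conclusion to the spin system through Dirichlet forms. Progress is measured by the logarithm $D$ of the largest value of the density of $X_t$ with respect to $\pi$, after a negligible amount of mass has been discarded. A profile at distance $\varepsilon$ from a critical point $y_*$ corresponds to $|D-nF(y_*)|$ of order at most $n\varepsilon^2$. The exponential growth of $\varepsilon$ from $n^{-1/2}$ to $1$ is thus replaced by geometric growth of $|D-nF(y_*)|$, and each critical point costs a time $O(\log n)$.

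Several tools are borrowed. The auxiliary Gaussian field and Lemma \ref{lem:cond} follow Bauerschmidt and Bodineau \cite{BB}; see \cite{BBD} for a related argument on random regular graphs. The leading eigenvector is treated separately as in \cite{KLR,KLV,GPY}. The splitting of entropy is the two-scale method of \cite{GOVW}, and the decay of $L^2$ norms in stages resembles the spectral profile method \cite{GMT}. We believe that Theorem \ref{thm:levels}, and its use to cross the critical values one at a time, are new.

We do not treat small $d$, inverse temperatures much larger than $d^{-1/2}$, or the values in $\mathcal B$. Unlike \cite{LT}, we bound the length of each critical window but do not identify a limit law for the trajectory.

The paper is organised as follows. Section \ref{sec:free} defines $F$ and collects estimates on it. Section \ref{sec:land} describes its critical points. Section \ref{sec:fluc} bounds the fluctuations of the profile. Section \ref{sec:crit} deals with the time windows spent near the critical points, and Section \ref{sec:whole} joins the pieces together.

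\section{The effective free energy}\label{sec:free}

In this section we introduce the auxiliary variables and show that the colouring is well behaved once they are given.

We work with a sequence of simple $d$-regular graphs $G=G_n$, with adjacency matrices $A$, such that
\begin{itemize}
\item[(G1)] every eigenvalue of $A$ except the largest has modulus at most $\lambda=2\sqrt d$;
\item[(G2)] for each $R$, the ball of radius $R$ about $v$ is a tree for all but $o(n)$ vertices $v$.
\end{itemize}
A random $d$-regular graph satisfies (G1) with probability tending to one \cite{Fr}, and its expected number of cycles of each fixed length is bounded. Our constants do not depend on the sequence. The results therefore hold with probability tending to one for the random graph. To see this, let $R_n\to\infty$ slowly and apply them to the worst graph that satisfies (G1) and has at most $n/R_n$ vertices whose $R_n$-ball is not a tree.

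Put
\[
b=\beta d,\qquad\delta=\beta\lambda,\qquad a=b+2\delta .
\]
We assume that $\delta\le\delta_0\le1/12$ and $d\ge d_0$, where $\delta_0$ and $d_0$ depend only on $q$ and are chosen in Section \ref{sec:land}. Then $c_0=\delta_0/2$. Constants $C_q$ depend only on $q$. Constants $C,c>0$ may also depend on $d$, $\beta$ and $\gamma$. We always take $n$ sufficiently large.

Let $P_t$ be the semigroup of the dynamics and let $\|\cdot\|_p$ be the norm of $L^p(\pi)$. The Dirichlet form is $\cE(f)=\sum_v\pi(\Var_vf)$, where $\Var_v$ is the variance in $\sigma_v$ given the other colours. Let $\omega_v$ be the oscillation of $f$ in $\sigma_v$ with the other colours fixed, and put $\Gamma f=\sum_v\omega_v^2$. Each colour has conditional probability at least $e^{-b}/q$, so
\begin{equation}\label{eq:gamma}
\pi(\Gamma f)\le q^2e^{2b}\,\cE(f).
\end{equation}
We write $\Ent(f)=\E f\log f-\E f\log\E f$. For $x\in\R^q$, put $\ell(x)=\log\sum_ie^{x_i}$ and $p(x)=\nabla\ell(x)$. The matrix $Dp=\diag(p)-pp^T$ is positive semidefinite and its absolute row sums are at most $1/2$.

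Encode $\sigma_v$ by the basis vector $s_v=e_{\sigma_v}\in\R^q$, so that $m=n^{-1}\sum_vs_v$. Let $K=\beta(A+2\lambda I)$ act on $(\R^q)^n$. It has eigenvalue $a$ on constant vectors, and its eigenvalues on $\mathcal H=\{\phi:\sum_v\phi_v=0\}$ lie in $[\delta,3\delta]$. Since $\langle s,s\rangle=n$, we have $\pi(\sigma)\propto\exp(\frac12\langle s,Ks\rangle)$.

Sample $\sigma$ from $\pi$, and then sample $\psi$ from the Gaussian law with mean $Ks$ and covariance $K$. The joint density is proportional to $\exp(-\frac12\langle\psi,K^{-1}\psi\rangle+\langle\psi,s\rangle)$. Write $\psi_v=y+\phi_v$ with $y\in\R^q$ and $\phi\in\mathcal H$. We read off the following facts.
\begin{itemize}
\item Given $\sigma$, the vector $y$ is Gaussian with mean $am(\sigma)$ and covariance $(a/n)I$.
\item Given $\psi$, the colours $\sigma_v$ are independent with laws $p(\psi_v)$.
\item Given $y$, the field $\phi$ has density proportional to $e^{-U_y}$ on $\mathcal H$, where $U_y(\phi)=\frac12\langle\phi,K^{-1}\phi\rangle-\sum_v\ell(y+\phi_v)$.
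\item Given $y$, the law of $\sigma$ is
\begin{equation}\label{eq:tilt}
\PP(\sigma\mid y)\propto\pi(\sigma)\exp\big(n\langle y,m\rangle-na|m|^2/2\big).
\end{equation}
\end{itemize}
Let $\rho=e^{-nF}$ be the density of $y$. We call $F$ the \emph{effective free energy}. It is invariant under permutations of the colours.

We use the Bakry--\'Emery theorem \cite{BGL}. If $\nabla^2U\succeq\kappa I$ on a convex subset of a Euclidean space, then the probability measure proportional to $e^{-U}$ on that set satisfies $\Var\Theta\le\kappa^{-1}\E|\nabla\Theta|^2$ and $\Ent(\Theta^2)\le2\kappa^{-1}\E|\nabla\Theta|^2$ for smooth $\Theta$.

\begin{lemma}\label{lem:phi}
Given $y$, the field $\phi$ satisfies these two inequalities with $\kappa^{-1}=4\delta$, and $\E[|\phi|^2\mid y]\le4q\delta n$.
\end{lemma}
\begin{proof}
On $\mathcal H$ we have $\nabla^2U_y\succeq(\frac1{3\delta}-\frac12)I\succeq\frac1{4\delta}I$, which gives the first claim. The gradient of $U_y$ along $\mathcal H$ vanishes at $0$, so $\langle\phi,\nabla U_y(\phi)\rangle\ge|\phi|^2/(4\delta)$. By integration by parts, the left side has mean $\dim\mathcal H\le qn$.
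\end{proof}

\begin{lemma}\label{lem:cond}
For every real function $f$ of $\sigma$ and every $y$,
\[
\Var(f\mid y)\le\E[\Gamma f\mid y],\qquad\Ent(f^2\mid y)\le3\,\E[\Gamma f\mid y].
\]
\end{lemma}
\begin{proof}
For a function of one colour with oscillation $\omega$, under any law, we have $\Var f\le\omega^2/4$ and $\Var(f^2)\le2\omega^2\E f^2$. Hence also $\Ent(f^2)\le\Var(f^2)/\E f^2\le2\omega^2$. Given $\psi$ the colours are independent, so by tensorisation
\[
\Var(f\mid\psi)\le\tfrac14\E[\Gamma f\mid\psi],\qquad\Ent(f^2\mid\psi)\le2\,\E[\Gamma f\mid\psi].
\]
Put $\Theta_1=\E[f\mid\psi]$ and $\Theta_2=\E[f^2\mid\psi]^{1/2}$. Differentiating a conditional mean in $\psi_v$ gives its covariance with $s_v$, which can be computed by integrating over $\sigma_v$ first. The one-colour bounds and Cauchy--Schwarz then give $|\nabla\Theta_1|^2\le\frac14\E[\Gamma f\mid\psi]$ and $|\nabla\Theta_2|^2\le\frac12\E[\Gamma f\mid\psi]$. Now use
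\[
\Var(f\mid y)=\E[\Var(f\mid\psi)\mid y]+\Var(\Theta_1\mid y),\qquad
\Ent(f^2\mid y)=\E[\Ent(f^2\mid\psi)\mid y]+\Ent(\Theta_2^2\mid y),
\]
and apply Lemma \ref{lem:phi} to the last term in each.
\end{proof}

Set $\mu(y)=\E[m\mid y]$ and $\Sigma(y)=n\Cov(m\mid y)$. Differentiating the Gaussian mixture $\rho$ gives
\begin{equation}\label{eq:deriv}
\nabla F(y)=y/a-\mu(y),\qquad\nabla^2F(y)=I/a-\Sigma(y).
\end{equation}
Note that $|\mu|\le1$ and $\Sigma\one=0$.

\begin{lemma}\label{lem:est}
For all $y$ we have $0\preceq\Sigma(y)\preceq I$ and
\[
|\mu(y)-p(y)|+\|\Sigma(y)-Dp(y)\|\le C_q\sqrt\delta .
\]
If $y_i\le\max_jy_j-t$ with $t>0$, then $\Sigma_{ii}(y)\le2e^{-t/2}+64q\delta/t^2$.
\end{lemma}
\begin{proof}
Let $\bar p=n^{-1}\sum_vp(y+\phi_v)$. Conditioning on $\psi$ gives $\mu=\E[\bar p\mid y]$ and
\[
\Sigma=\E\Big[\frac1n\sum_vDp(y+\phi_v)\Bigm|y\Big]+n\Cov(\bar p\mid y).
\]
By Lemma \ref{lem:phi}, for $e\in\R^q$,
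\[
n\Var(\langle e,\bar p\rangle\mid y)\le4\delta\,\E\Big[\frac1n\sum_v|Dp(y+\phi_v)e|^2\Bigm|y\Big]\le\delta|e|^2 .
\]
The first two claims follow, using the bound on $\E[|\phi|^2\mid y]$ and the fact that $p$ and $Dp$ are Lipschitz. Since $(Dp)_{ii}\le p_i$ and $|Dp\,e_i|^2\le2p_i$, the same formulas give $\Sigma_{ii}\le(1+8\delta)\mu_i\le2\mu_i$. Finally, $p_i(y+\phi_v)\le e^{-t/2}$ unless $|\phi_v|^2\ge t^2/8$. Markov's inequality gives $\mu_i\le e^{-t/2}+32q\delta/t^2$.
\end{proof}

\section{Critical points of the free energy}\label{sec:land}

We now show that the critical points of $F$ are non-degenerate, uniformly in $n$, and we identify the stable ones. Let $\cY$ be the set of critical points. By \eqref{eq:deriv} it lies in the ball $|y|\le a$. The section is devoted to the following result.

\begin{theorem}\label{thm:land}
There is a set $\mathcal B\subset(0,\beta_h]$ of at most $q$ values such that, for $\beta\notin\mathcal B$, there are $r,\kappa>0$ and $J$, independent of $n$, with $|\cY|\le J$ and the following properties.
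\begin{itemize}
\item[(i)] The balls $B(y_*,4r)$, $y_*\in\cY$, are disjoint, and $|\nabla F(y)|\ge\kappa\dist(y,\cY)$ for all $y$.
\item[(ii)] For each $y_*\in\cY$ there is an orthogonal splitting $\R^q=E^-\oplus E^+$ such that, throughout $B(y_*,4r)$,
\begin{equation}\label{eq:split}
\langle w,\nabla^2F\,w\rangle\le-\kappa|w|^2\quad(w\in E^-),\qquad\langle w,\nabla^2F\,w\rangle\ge\kappa|w|^2\quad(w\in E^+).
\end{equation}
\item[(iii)] Call $y_*$ stable if $E^-=\{0\}$. The stable points are $y_0=am^0$ if $\beta<\beta_h$, together with $q$ points $y_1,\dots,y_q$ if $\beta>\beta_u$. The latter are permuted by permutations of the colours, and the $i$th coordinate of $y_i$ exceeds its other coordinates by at least $8r$.
\end{itemize}
\end{theorem}

We may decrease $r$ whenever convenient. For each stable point $y_j$ we define the phase
\[
\Omega_j=\{\sigma:|am(\sigma)-y_j|\le2r\}.
\]
Let $\mathsf R$ be the reflection equal to $-I$ on $E^-$ and to $I$ on $E^+$. Since $\nabla^2F$ is symmetric, \eqref{eq:split} implies $\langle\mathsf Rw,\nabla^2F\,w\rangle\ge\kappa|w|^2$ for all $w$. On any convex set where \eqref{eq:split} holds, it follows that
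\begin{equation}\label{eq:mono}
\langle\mathsf R(y-y'),\nabla F(y)-\nabla F(y')\rangle\ge\kappa|y-y'|^2 .
\end{equation}

\begin{lemma}\label{lem:crit}
Let $\eta>0$. Suppose there are finitely many disjoint bounded open convex sets $R_k$, and compact sets $R_k'\subset R_k$, all independent of $n$, such that \eqref{eq:split} holds on each $R_k$ for some splitting. Suppose also that $\{|\nabla F|\le\eta\}$ is contained in $\bigcup_kR_k'$ and meets every $R_k$. Then $F$ has exactly one critical point in each $R'_k$ and no others, and (i) and (ii) hold.
\end{lemma}
\begin{proof}
A minimiser of $|\nabla F|$ on $\overline{R_k}$ lies in $R_k'$, and so is interior. At that point $\nabla^2F\,\nabla F=0$. The Hessian is invertible, so the point is critical. By \eqref{eq:mono} it is the only critical point in $R_k$, and the gradient bound in (i) holds on $R_k$. Outside the sets $R_k$ we have $|\nabla F(y)|\ge\max\{\eta,|y|/a-1\}$, which gives the same bound with a smaller $\kappa$. Take $4r$ less than the distance from each $R_k'$ to the complement of $R_k$.
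\end{proof}

We consider separately the cases $a\ge a_0$ and $a\le a_0$, where $a_0\ge4q$ is a large constant depending on $q$.

\subsection{Low temperatures}

\begin{lemma}\label{lem:low}
If $a_0$ is large enough and $\delta_0$ is small enough, then Theorem \ref{thm:land} holds for $a\ge a_0$.
\end{lemma}
\begin{proof}
For non-empty $S\subset\{1,\dots,q\}$, put $z_S=a\one_S/|S|$ and
\[
R_S=\{y:|y-z_S|<a/(4q),\ |y_i-y_j|<1\text{ for }i,j\in S\}.
\]
Define $R_S'$ by halving both bounds and making the inequalities weak. The sets $R_S$ are disjoint, since their centres are at least $a/q$ apart.

Suppose that $|\nabla F(y)|\le\eta$, and put $\varepsilon=\eta+\sqrt\delta+a^{-1/2}$. By Lemma \ref{lem:est}, $|y/a-p(y)|\le C_q\varepsilon$. Let $S=\{i:y_i\ge\max_jy_j-\sqrt a\}$. For $i,j\in S$ we get $|p_i-p_j|\le C_q\varepsilon$. As $\max_ip_i\ge1/q$, this gives $|y_i-y_j|=|\log(p_i/p_j)|\le C_q\varepsilon$ when $\varepsilon$ is small. For $l\notin S$ we have $p_l\le e^{-\sqrt a}\le\varepsilon$. Hence $|y-z_S|\le C_q\varepsilon a$, and $y\in R_S'$ if $\varepsilon$ is small enough in terms of $q$. Fix such an $\eta$. For every $S$ we also have $|\nabla F(z_S)|\le C_q(\sqrt\delta+e^{-a/q})\le\eta$, once $\delta_0$ is small and $a_0$ is large.

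On $R_S$, let $E^-$ consist of the vectors supported on $S$ with sum zero. Then $E^+$ consists of the vectors that are constant on $S$. For $w\in E^-$, the quantity $\langle w,Dp\,w\rangle$ is the variance of $w$ under $p$, so it is at least $\min_{i\in S}p_i\,|w|^2\ge|w|^2/(eq)$. By Lemma \ref{lem:est},
\[
\langle w,\nabla^2F\,w\rangle\le\Big(\frac1a+C_q\sqrt\delta-\frac1{eq}\Big)|w|^2\le-\frac{|w|^2}{4q}.
\]
For $l\notin S$ we have $y_l\le\max_jy_j-a/(2q)$, so $\Sigma_{ll}\le C_q/a^2$. Every $w\in E^+$ differs by a multiple of $\one$ from a vector supported outside $S$, and $\Sigma\one=0$. Hence $\langle w,\Sigma w\rangle\le C_q|w|^2/a^2\le|w|^2/(2a)$. This proves \eqref{eq:split} with $\kappa=1/(2a)$.

Lemma \ref{lem:crit} now applies. The stable points are those with $|S|=1$. This agrees with (iii), because $a\ge4q$ implies $\beta>\beta_h$ for large $d$.
\end{proof}

\subsection{Convergence at moderate temperatures}

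Now let $a\le a_0$. Then $\beta\le a_0/d$ and $\delta\le2a_0/\sqrt d$ are as small as we wish when $d_0$ is large. To obtain exact thresholds we compute the limit of $F$. We first show that the convergence will extend to second derivatives.

\begin{lemma}\label{lem:third}
The third derivatives of $F$ are bounded by $C_q$.
\end{lemma}
\begin{proof}
Let $K_0=K-(a/n)\one\one^T$, which equals $K$ on $\mathcal H$ and vanishes on constants. Its norm is at most $3\delta$ on $\ell^2$ and at most $2a$ on $\ell^\infty$. By Riesz--Thorin, its norm on $\ell^4$ is at most $\sqrt{6a\delta}\le1$. Consider the diffusion on $\mathcal H$ given by
\[
d\phi=\big(-\phi+K_0\,p(y+\phi)\big)dt+\sqrt{2K_0}\,dW,\qquad\phi(0)=0,
\]
where $p$ acts at each vertex. Its drift is $-K_0\nabla U_y$, so the law of $\phi$ given $y$ is invariant. Two solutions with the same noise approach each other exponentially fast, so the diffusion converges to that law.

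Use the same noise for every $y$. Let $\phi'$ and $\phi''$ be the first two derivatives in $y$ along a unit vector $e$. They start from zero and satisfy
\[
\dot\phi'=-\phi'+K_0\,Dp\,(e+\phi'),\qquad
\dot\phi''=-\phi''+K_0\big[Dp\,\phi''+D^2p\,(e+\phi',e+\phi')\big].
\]
Use the normalised norms $|w|_k=(n^{-1}\sum_{v,i}|w_{v,i}|^k)^{1/k}$, in which $Dp$ has norm at most $1/2$. Variation of constants gives first $|\phi'|_4\le1$ and then $|\phi''|_2\le C_q$, at all times. Hence $n^{-1}\sum_vp(y+\phi_v(t))$ has second derivative along $e$ bounded by $C_q$. Take expectations and let $t\to\infty$. The same bound then holds for the second differences of the smooth function $\mu$, and the lemma follows from \eqref{eq:deriv}.
\end{proof}

Put $\theta=e^\beta-1$ and define maps from $\R^q$ to itself by
\[
\Lambda(x)_i=\log(1+\theta p_i(x)),\qquad H(x)=x-(d-1)\Lambda(x),\qquad Y(x)=H(x)+a\,p(x+\Lambda(x)).
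\]
The map $\Lambda$ is unchanged when a multiple of $\one$ is added to $x$. It is bounded by $C_q\beta$, as are its first two derivatives, and $D\Lambda=\beta Dp+O(\beta^2)$. Thus $\|DY-I\|\le C_q(\delta+a_0\beta)\le1/2$, and $Y$ is a diffeomorphism of $\R^q$.

\begin{lemma}\label{lem:limit}
As $n\to\infty$, $\nabla F\to a^{-1}H\circ Y^{-1}$ locally uniformly, together with first derivatives.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:third} it is enough to prove pointwise convergence. Fix $y$ and let $\nu_n$ be the measure \eqref{eq:tilt}. Pass to a subsequence along which $\mu(y)\to\mu_*$, and put $h=y-a\mu_*$.

Choose $R_n\to\infty$ so that all but $o(n)$ vertices have a tree as their $R_n$-ball, and call these vertices good. Let $\nu$ be any weak limit of $\nu_n$ seen from a sequence of good vertices. It is a measure on colourings of the $d$-regular tree. Under $\nu_n$, the conditional law of one colour is that of the Potts model with external field $y-am+O(1/n)$. Also $m\to\mu_*$ in probability, because $\Sigma\preceq I$. So $\nu$ is a Gibbs measure with field $h$.

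We claim that $\nu$ is extreme. Glauber dynamics on the tree is reversible for every Gibbs measure, and local functions form a core for it \cite[Chapters I and IV]{Lig}. The first inequality of Lemma \ref{lem:cond} passes to the limit for local functions, so this dynamics has a spectral gap in $L^2(\nu)$. If $\nu'\le C\nu$ is another Gibbs measure, then $\nu'(f)=\nu'(P_tf)\to\nu(f)$ for local $f$. Hence $\nu'=\nu$, which proves the claim.

An extreme Gibbs measure is a limit of finite-volume measures with a fixed boundary condition \cite[Theorem 7.12]{Geo}. Applying the tree recursion to these measures and passing to a subsequence, we obtain vectors $x_{u\to v}$ and $\xi_v$ such that
\[
\xi_v=h+\sum_{u\sim v}\Lambda(x_{u\to v}),\qquad x_{u\to v}=\xi_u-\Lambda(x_{v\to u}),
\]
and such that the marginal of $\nu$ at $v$ is $p(\xi_v)$. Since $\Lambda$ is a contraction, the equations $\alpha=\Lambda(\xi-\alpha')$, $\alpha'=\Lambda(\xi'-\alpha)$ have a unique solution. Write $\alpha=\Phi(\xi,\xi')$, so that $\Lambda(x_{u\to v})=\Phi(\xi_u,\xi_v)$. Differentiating the equations shows that
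\[
\Phi(\xi,\xi')=\Lambda(\xi)+\Psi(\xi,\xi'),\qquad\text{where $\Psi$ is $C_q\beta^2$-Lipschitz.}
\]
Both $\Phi$ and $\Psi$ are unchanged when multiples of $\one$ are added to their arguments.

Return to $G_n$. Let $\zeta_v$ be the vector with sum zero for which the marginal of $\nu_n$ at $v$ is $p(\zeta_v)$. These vectors are uniformly bounded. Since the sequence of good vertices above was arbitrary, we have, modulo $\one$ and uniformly over good $v$,
\[
\zeta_v=h+\sum_{u\sim v}\Lambda(\zeta_u)+\sum_{u\sim v}\Psi(\zeta_u,\zeta_v)+o(1).
\]
Let $\varsigma$ be the standard deviation of $\zeta_v$ for a uniformly chosen $v$. By (G1), the first sum has standard deviation at most $C_q\lambda\beta\varsigma$. The second has standard deviation at most $C_qd\beta^2\varsigma$. Both coefficients are small, so $\varsigma\to0$.

Along a further subsequence, $\zeta_v$ therefore converges in mean square to a constant $\zeta$. It satisfies $\mu_*=p(\zeta)$ and $\zeta=h+d\,\Phi(\zeta,\zeta)$ modulo $\one$. Put $x=h+(d-1)\Phi(\zeta,\zeta)$. Then $\Phi(\zeta,\zeta)=\Lambda(x)$, so $h=H(x)$ and $\mu_*=p(x+\Lambda(x))$. Thus $y=Y(x)$, and $\nabla F(y)\to h/a=H(Y^{-1}(y))/a$. This limit does not depend on the subsequence.
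\end{proof}

The zeros of $H$ are the constant fixed points of the tree recursion, which are studied in \cite{GSVY}. We include the short analysis needed for large $d$.

\begin{lemma}\label{lem:zeros}
There is a set $\mathcal B\subset(0,\beta_h]$ of at most $q$ values such that, for $\beta\notin\mathcal B$, the map $H\circ Y^{-1}$ has finitely many zeros and its derivative is invertible at each of them. The derivative is positive definite exactly at $am^0$ if $\beta<\beta_h$, and at $q$ further zeros if $\beta>\beta_u$. Each colour is the strictly largest coordinate of one of these $q$ zeros.
\end{lemma}
\begin{proof}
If $H(x)=0$, then all $x_i$ are positive, and $\chi(x_i)$ does not depend on $i$, where $\chi(t)=(e^{t/(d-1)}-1)e^{-t}$. The function $\chi$ is strictly increasing and then strictly decreasing. So either $x$ is constant, or it equals $x_+$ on a set $S$ of size $k\in\{1,\dots,q-1\}$ and $x_-<x_+$ elsewhere, with $\chi'(x_+)<0<\chi'(x_-)$.

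There is exactly one constant zero, and $Y$ maps it to $am^0$. There $DH$ fixes $\one$ and multiplies vectors of sum zero by $1-(d-1)\theta/(q+\theta)$. This has the sign of $\beta_h-\beta$.

In the other case put $\tau=x_+-x_-$. The difference between the two values of $H$ is
\begin{equation}\label{eq:tau}
\tau-(d-1)\log\frac{ke^\tau+q-k+\theta e^\tau}{ke^\tau+q-k+\theta}.
\end{equation}
Each positive root gives exactly one zero of $H$ for each $S$, because $H(x+t\one)=H(x)+t\one$. Any root satisfies $\tau\le(d-1)\beta\le a_0$. The roots are the solutions of
\[
\theta=\theta_k(\tau):=\frac{(e^{\tau/(d-1)}-1)(ke^\tau+q-k)}{e^\tau-e^{\tau/(d-1)}},
\]
and $\theta_k(0+)=q/(d-2)$. As $d\to\infty$, the functions $(d-1)\theta_k$ converge to $k\tau+q\tau/(e^\tau-1)$, uniformly on a complex neighbourhood of $[0,a_0]$. The limit has positive second derivative. So $\theta_k$ is strictly convex on $[0,a_0]$ for large $d$. It takes each value at most twice there, and has at most one critical value, which is less than $q/(d-2)$. Let $\mathcal B$ consist of $\beta_h$ and those $\beta$ for which $\theta$ is one of these critical values.

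By symmetry, $DH$ and $DY$ act as scalars on four spaces: the vectors of sum zero supported on $S$, those supported on $S^c$, the span of $\one$, and the span of $\one_S$ modulo $\one$. The scalars for $DY$ are positive, since $\|DY-I\|\le1/2$. So the scalars for $DH$ determine the signs of the eigenvalues of $DH(DY)^{-1}$. This matrix is symmetric by Lemma \ref{lem:limit}.

On the first two spaces the scalars for $DH$ are $1-(d-1)(1-e^{-x_\pm/(d-1)})$, which have the signs of $\chi'(x_\pm)$. On the third the scalar is $1$. On the fourth it is the $\tau$-derivative of \eqref{eq:tau}. This has the sign of $\theta_k'(\tau)$, because \eqref{eq:tau} has negative derivative in $\theta$. Thus no eigenvalue vanishes for $\beta\notin\mathcal B$, and all are positive exactly when $k=1$ and $\theta_1'(\tau)>0$.

Finally, $\inf_{\tau>0}\theta_1=e^{\beta_u}-1$ and $\theta_1(\tau)\to\infty$ as $\tau\to\infty$. For $\beta>\beta_u$ the largest root therefore exists and lies in $(0,a_0]$. By convexity it is the only root with $\theta_1'>0$. For $\beta\le\beta_u$ there is no such root. The corresponding zero is $Y(x)=a\,p(x+\Lambda(x))$, whose strictly largest coordinate is the element of $S$.
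\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:land}]
Lemma \ref{lem:low} covers $a\ge a_0$. For $a\le a_0$, take the $R_k$ to be small balls about the zeros in Lemma \ref{lem:zeros}, and the $R_k'$ to be the closed balls of half the radius. Split $\R^q$ according to the signs of the eigenvalues at each centre. By Lemma \ref{lem:limit} and the bound $|\nabla F(y)|\ge|y|/a-1$, the hypotheses of Lemma \ref{lem:crit} hold for small $\eta$ and large $n$. Part (iii) follows from Lemma \ref{lem:zeros} and the symmetry of $F$.
\end{proof}

From now on we assume that $\beta\notin\mathcal B$.

\section{Fluctuations of the colour profile}\label{sec:fluc}

We begin by showing that, from a uniform start, the profile stays near $m^0$ for a logarithmic time. As in \cite{LT}, the argument uses a pulled-back martingale. Here the semigroup takes the place of the flow.

\begin{lemma}\label{lem:var}
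If $X_0$ is uniformly distributed, then $\E|m(X_t)-m^0|^2\le(1+1/b)\,e^{2bt}/n$.
\end{lemma}
\begin{proof}
Changing the colour of one neighbour changes the update law at a vertex by at most $\beta$ in total variation. Couple the updates of two copies optimally. The expected number of disagreements then grows at rate at most $b$, so changing one colour changes $P_tm$ by at most $\sqrt2e^{bt}/n$. The martingale $s\mapsto P_{t-s}m(X_s)$ jumps at rate at most $n$. Its increment over $[0,t]$ therefore has mean square at most $e^{2bt}/(bn)$. By the Efron--Stein inequality its initial value has variance at most $e^{2bt}/n$. Its mean is $m^0$ by symmetry.
\end{proof}

We next compare the Dirichlet form of the spin system with that of a diffusion in $y$. For $f\not\equiv0$, put
\[
\bar f(y)=\E[f\mid y],\qquad g(y)=\E[f^2\mid y]^{1/2}.
\]

\begin{lemma}\label{lem:grad}
We have
\begin{align}
\frac1n\int\big(|\nabla\bar f|^2+|\nabla g|^2\big)\rho\,dy&\le C\,\cE(f),\label{eq:grad}\\
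n\,\E\big[f^2\dist(y,\cY)^2\big]&\le C\big(\|f\|_2^2+\cE(f)\big).\label{eq:conc}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:tilt}, $\nabla\bar f=n\Cov(f,m\mid y)$. Since $\Sigma\preceq I$, this gives $|\nabla\bar f|^2\le n\Var(f\mid y)$. The bound $\Sigma\preceq I$ holds for every $y$, so \eqref{eq:tilt} also gives
\[
\log\E\big[e^{n\langle w,m-\mu(y)\rangle}\mid y\big]\le n|w|^2/2\qquad(w\in\R^q).
\]
By the variational formula for entropy,
\[
n\langle w,\Cov(f^2,m\mid y)\rangle\le\Ent(f^2\mid y)+ng^2|w|^2/2 .
\]
Optimise over $w$ and use $\nabla g^2=n\Cov(f^2,m\mid y)$ to get $|\nabla g|^2\le\frac n2\Ent(f^2\mid y)$. Now \eqref{eq:grad} follows from Lemma \ref{lem:cond} and \eqref{eq:gamma}.

Integrating by parts, and using $\Delta F\le q/a$,
\[
n\int g^2|\nabla F|^2\rho=\int\big(g^2\Delta F+2g\langle\nabla g,\nabla F\rangle\big)\rho
\le\frac qa\|f\|_2^2+\frac n2\int g^2|\nabla F|^2\rho+\frac2n\int|\nabla g|^2\rho .
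\]
Together with \eqref{eq:grad} and Theorem \ref{thm:land}(i), this proves \eqref{eq:conc}.
\end{proof}

Define the set of \emph{critical levels} by $\cD=\{nF(y_*):y_*\in\cY\}$. It has at most $J$ elements. They lie in $[-Cn,Cn]$, because $\rho$ is a mixture of Gaussian densities with covariance $(a/n)I$ and centres in the ball $|y|\le a$. The main result of this section says that a probability density which changes slowly must have its logarithm close to a critical level.

\begin{theorem}\label{thm:levels}
If $\|f\|_2=1$, then
\begin{align}
\E\big[f^2\,|\log f^2-nF(y)|\big]&\le C\big(\cE(f)+\log n\big),\label{eq:lev1}\\
\pi\big(f^2\dist(\log f^2,\cD)\big)&\le C\big(\cE(f)+\log n\big).\label{eq:lev2}
\end{align}
\end{theorem}
\begin{proof}
Write $\log f^2-nF(y)=\log(f^2/g^2)+\log(g^2\rho)$. Since $t|\log t|\le t\log t+1$ for $t\ge0$, Lemma \ref{lem:cond} and \eqref{eq:gamma} give
\[
\E\big[f^2|\log(f^2/g^2)|\big]\le\E\Ent(f^2\mid y)+1\le C\cE(f)+1 .
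\]
The function $\tilde\rho=g^2\rho$ is the density of $y$ when $\sigma$ has law $f^2\pi$. It is a Gaussian mixture of the kind just described, so $\tilde\rho\le Cn^{q/2}$ and $\int|y|^2\tilde\rho\le C$. Considering separately whether or not $\tilde\rho\ge e^{-|y|^2}$, we see that $\tilde\rho\log(1/\tilde\rho)\le|y|^2\tilde\rho+e^{-|y|^2/2}$. Hence $\int\tilde\rho|\log\tilde\rho|\le C\log n$, and \eqref{eq:lev1} follows.

The Hessian of $F$ is bounded, so $\dist(nF(y),\cD)\le Cn\dist(y,\cY)^2$. Combining \eqref{eq:lev1} with \eqref{eq:conc} gives \eqref{eq:lev2}.
\end{proof}

\section{The critical time windows}\label{sec:crit}

Theorem \ref{thm:levels} says nothing about densities whose logarithm is within $O(\log n)$ of a critical level. In this section we show that such a level is crossed in time $O(\log n)$, apart from mass that settles in a phase.

\subsection{Escape from an unstable point}

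The following lemma bounds the rate of escape. A neighbourhood of an unstable point, pulled back along the flow for time $t$, has width $O(e^{-\kappa t})$.

\begin{lemma}\label{lem:unstable}
Let $y_*\in\cY$ be unstable, and let $\Theta$ be smooth with compact support in $B=B(y_*,3r)$. Then
\[
\frac1n\int|\nabla\Theta|^2\rho\ge\kappa\int\Theta^2\rho .
\]
\end{lemma}
\begin{proof}
The diffusion $dZ=-\nabla F(Z)\,dt+\sqrt{2/n}\,dW$ is reversible for $\rho$, and the left side is its Dirichlet form. Let $Z$ and $Z'$ be solutions with the same noise, and put $w=Z-Z'$ and $Q=-\langle\mathsf Rw,w\rangle$. While both solutions are in $B$, \eqref{eq:mono} gives
\[
\dot Q=2\langle\mathsf Rw,\nabla F(Z)-\nabla F(Z')\rangle\ge2\kappa|w|^2\ge2\kappa Q .
\]
If $w_0\in E^-$ and both solutions stay in $B$ up to time $t$, it follows that
\[
|w_0|^2=Q_0\le e^{-2\kappa t}Q_t\le(6r)^2e^{-2\kappa t}.
\]
Fix the noise and a direction in $E^-$. The set of starting points that stay in $B$ up to time $t$ meets each line in that direction in a set of diameter at most $6re^{-\kappa t}$. So its volume is at most $Ce^{-\kappa t}$.

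Let $P^B_t$ be the semigroup of $Z$ killed on leaving $B$, and normalise so that $\int\Theta^2\rho=1$. The spectral theorem and Jensen's inequality give the first inequality below, and averaging the volume bound over the noise gives the second:
\[
\exp\Big(-\frac tn\int|\nabla\Theta|^2\rho\Big)\le\int\Theta\,(P^B_t\Theta)\,\rho\le C\|\Theta\|_\infty^2\|\rho\|_\infty\,e^{-\kappa t}.
\]
Let $t\to\infty$ with $n$ fixed.
\end{proof}

Define $\Pi f=\sum_j\pi_j(f)\one_{\Omega_j}$, where the sum is over the phases. This is an orthogonal projection in $L^2(\pi)$ and a contraction in $L^1(\pi)$. We now transfer Lemma \ref{lem:unstable} to the spin system.

\begin{theorem}\label{thm:gap}
If $\Pi f=0$, then $\|f\|_2^2\le C\cE(f)$.
\end{theorem}
\begin{proof}
Assume that $\|f\|_2=1$. We split $\E f^2$ according to the position of $y$. By \eqref{eq:conc}, the event $\dist(y,\cY)\ge r$ contributes at most $C(1+\cE(f))/n$.

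Let $y_*$ be unstable. Take a smooth cut-off function $\vartheta$ equal to one on $B(y_*,r)$ and supported in $B(y_*,2r)$. Lemma \ref{lem:unstable} applied to $\vartheta g$, together with \eqref{eq:grad}, gives
\[
\E[f^2;y\in B(y_*,r)]\le\frac1{\kappa n}\int|\nabla(\vartheta g)|^2\rho\le C\cE(f)+C/n .
\]

Let $y_j$ be stable and put $B=B(y_j,3r)$. On $B$ we have $\nabla^2(nF)\succeq n\kappa I$. Let $\alpha$ be the mean of $\bar f$ under $\rho$ conditioned on $B$. By the Bakry--\'Emery theorem, Lemma \ref{lem:cond} and \eqref{eq:grad},
\[
\E[(f-\alpha)^2;y\in B]\le\E\Var(f\mid y)+\frac1{\kappa n}\int_B|\nabla\bar f|^2\rho\le C\cE(f).
\]
For every $\sigma$ we have $\PP(|y-am|\ge r\mid\sigma)\le C/n$. In particular, $\PP(y\in B\mid\sigma)\ge1/2$ on $\Omega_j$. Since $\pi_j(f)=0$, it follows that
\[
\pi(f^2;\Omega_j)\le\pi((f-\alpha)^2;\Omega_j)\le C\cE(f).
\]
Outside $\Omega_j$ we have $\PP(y\in B(y_j,r)\mid\sigma)\le C/n$. Therefore $\E[f^2;y\in B(y_j,r)]\le C\cE(f)+C/n$.

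Adding the contributions gives $1\le C\cE(f)+C/n$, which proves the theorem for large $n$.
\end{proof}

\subsection{Crossing a critical level}

We first check that mass which has settled in a phase stays there.

\begin{lemma}\label{lem:stable}
For each phase,
\[
\cE(\one_{\Omega_j})\le e^{-cn}e^{-nF(y_j)},\qquad\cE(\one_{\Omega_j})\le e^{-cn}\pi(\Omega_j).
\]
Consequently, for all $f$ and $t$,
\begin{equation}\label{eq:stay}
\cE(\Pi f)\le Ce^{-cn}\|f\|_2^2,\qquad\|P_t\Pi f-\Pi f\|_1\le2te^{-cn}\|f\|_1 .
\end{equation}
\end{lemma}
\begin{proof}
The quantity $\cE(\one_{\Omega_j})$ is the rate of exits from $\Omega_j$ in equilibrium. An exit can occur only from a colouring with $2r-C/n\le|am-y_j|\le2r$. Given such a colouring, $r\le|y-y_j|\le3r$ with probability at least $1/2$. On that annulus $F\ge F(y_j)+\kappa r^2/2$. The total jump rate is at most $n$, so the first bound follows.

Now suppose that $|y-y_j|\le n^{-1/2}$. Then $\rho(y)\ge ce^{-nF(y_j)}$, and $a\mu(y)=y-a\nabla F(y)$ is within $Cn^{-1/2}$ of $y_j$. Since $\Sigma\preceq I$, we have $\PP(\Omega_j\mid y)\ge1/2$. Hence $\pi(\Omega_j)\ge cn^{-q/2}e^{-nF(y_j)}$, which gives the second bound after decreasing $c$.

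For \eqref{eq:stay}, expand $\Pi f$ in the indicators of the phases and use
\begin{equation}\label{eq:exit}
\tfrac12\|P_t\one_{\Omega_j}-\one_{\Omega_j}\|_1=\PP_\pi(X_0\in\Omega_j,X_t\notin\Omega_j)\le t\,\cE(\one_{\Omega_j}).\qedhere
\end{equation}
\end{proof}

Say that a real function $f$ has \emph{height} $D$ if $\|f\|_1\le1$ and $\|f\|_\infty\le e^D$. This property is preserved by $P_t$, and it implies $\|f\|_2^2\le e^D$. We pass from $L^2$ bounds back to heights by truncation:
\begin{equation}\label{eq:trunc}
\|w\|_2^2\le e^{D-2\Delta}\quad\Longrightarrow\quad\big\|w\one\{|w|>e^{D-\Delta}\}\big\|_1\le e^{-\Delta}.
\end{equation}

\begin{lemma}\label{lem:window}
For each $\gamma_1>0$ there is $C_1$ with the following property. If $f$ has height $D$, $0\le\Delta\le\gamma_1\log n$ and $t=C_1\log n$, then
\[
P_tf=\Pi P_tf+2f'+f'',
\]
where $f'$ has height $D-\Delta$ and $\|f''\|_1\le e^{-\Delta}$.
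\end{lemma}
\begin{proof}
Put $f_t=P_tf$ and $w_t=f_t-\Pi f_t$. By Theorem \ref{thm:gap} and \eqref{eq:stay},
\[
\frac d{dt}\|w_t\|_2^2=-2\cE(w_t)-2\cE(w_t,\Pi f_t)\le-\cE(w_t)+\cE(\Pi f_t)\le-c\|w_t\|_2^2+Ce^{-cn}e^D .
\]
So $\|w_t\|_2^2\le(e^{-ct}+Ce^{-cn})e^D$, which is at most $e^{D-2\Delta}$ at time $C_1\log n$ if $C_1$ is large. Also $\|w_t\|_1\le2$. Take $2f'=w_t\one\{|w_t|\le e^{D-\Delta}\}$ and apply \eqref{eq:trunc}.
\end{proof}

\section{Convergence from an arbitrary colouring}\label{sec:whole}

It remains to follow the process between the critical windows. There, a bounded time is enough to reduce the height by a fixed fraction of its distance from $\cD$.

\begin{lemma}\label{lem:regular}
There are constants $\gamma_0$ and $T_0$ with the following property. If $f$ has height $D$ and $\Delta:=\dist(D,\cD)/10\ge\gamma_0\log n$, then $P_{T_0}f=f'+f''$, where $f'$ has height $D-\Delta$ and $\|f''\|_1\le e^{-\Delta}$.
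\end{lemma}
\begin{proof}
Put $f_t=P_tf$ and $N_t=\|f_t\|_2^2$. Then $N_t$ is non-increasing and at most $e^D$. Suppose that $N_t\ge e^{D-2\Delta}$, and put $\hat f=|f_t|/\sqrt{N_t}$. On the set $\{|f_t|\ge e^{D-3\Delta}\}$ we have
\[
D-6\Delta\le\log\hat f^2\le D+2\Delta ,
\]
so $\dist(\log\hat f^2,\cD)\ge4\Delta$ there. The complement has $\hat f^2\pi$-measure at most $e^{D-3\Delta}\|f_t\|_1/N_t\le e^{-\Delta}\le1/2$. Thus \eqref{eq:lev2} gives $2\Delta\le C(\cE(\hat f)+\log n)$. If $\gamma_0\ge C$, we conclude that $\cE(\hat f)\ge\Delta/C$.

Since $\cE(f_t)\ge\cE(|f_t|)$, it follows that $\dot N_t=-2\cE(f_t)\le-2\Delta N_t/C$ for as long as $N_t\ge e^{D-2\Delta}$. Hence $N_{T_0}\le e^{D-2\Delta}$ with $T_0=C$, and \eqref{eq:trunc} completes the proof.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For each $\gamma>0$ there is $C$ such that, for all $\sigma$ and all $t\ge C\log n$,
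\[
\Big\|\PP_\sigma(X_t\in\cdot)-\sum_j\PP_\sigma(X_t\in\Omega_j)\,\pi_j\Big\|_{\rm TV}\le n^{-\gamma}.
\]
\end{theorem}
\begin{proof}
Let $f=\one_{\{\sigma\}}/\pi(\sigma)$. By reversibility, $P_tf$ is the density of $X_t$, and we must bound $\|P_tf-\Pi P_tf\|_1$. The function $f$ has height $D=n(\log q+b/2)$. Put $\Delta_0=\max\{\gamma_0,\gamma+1\}\log n$. As long as $D>-\Delta_0$, carry out one of the following steps, and then continue with the function $f'$ and the height that it provides.
\begin{itemize}
\item If $\dist(D,\cD)\ge10\Delta_0$, apply Lemma \ref{lem:regular}. This takes time $T_0$.
\item Otherwise apply Lemma \ref{lem:window} with $\Delta=30\Delta_0$. This takes time $C_1\log n$.
\end{itemize}
The resulting sequence of heights is decreasing and does not depend on $\sigma$.

After a step of the second kind, $D$ is more than $20\Delta_0$ below the critical level that caused it. So there are at most $J$ such steps. To count the steps of the first kind, fix $L\in\cD$ and consider those at which $L$ is the nearest critical level. If $D>L$, the step multiplies $D-L$ by $9/10$. If $D<L$, it multiplies $L-D$ by $11/10$. At the start of each of these steps, $10\Delta_0\le|D-L|\le Cn$, so there are at most $C\log n$ of them. The procedure therefore stops after $O(\log n)$ steps, at a time $T\le C\log n$. The last function has $L^1$ norm at most $e^{-\Delta_0}$.

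Each step discards a term of $L^1$ norm at most $e^{-\Delta_0}$. Each step of the second kind also sets aside a term in the range of $\Pi$, and doubles the coefficient of the remaining function. By \eqref{eq:stay}, the terms set aside change by at most $2^{J+1}Te^{-cn}$ each before time $T$. So the $L^1$ distance from $P_Tf$ to the range of $\Pi$ is at most $Ce^{-\Delta_0}\log n$. As $\Pi$ is a contraction that fixes its range,
\[
\|P_Tf-\Pi P_Tf\|_1\le2Ce^{-\Delta_0}\log n\le n^{-\gamma}.
\]
This holds for every $\sigma$. Averaging over the position at time $t-T$ extends it to all $t\ge T$.
\end{proof}

To describe the uniform start we need one more fact: when the disordered phase exists, it captures the process.

\begin{lemma}\label{lem:trap}
Let $\beta<\beta_h$ and let $X_0$ be uniformly distributed. There is $c>0$ such that $\PP(X_t\in\Omega_0)\to1$, uniformly for $\log n\le t\le e^{cn}$.
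\end{lemma}
\begin{proof}
Let $f_t$ be the density of $X_t$. We have $\Ent(f_0)\le Cn$ and $\frac d{dt}\Ent(f_t)=-\cE(f_t,\log f_t)\le-4\cE(\sqrt{f_t})$. Given $L>0$, there is therefore a time $s\le L$ with $\cE(\sqrt{f_s})\le Cn/L$. Let $y$ be Gaussian with mean $am(X_s)$ and covariance $(a/n)I$. By \eqref{eq:lev1},
\[
\E|\log f_s(X_s)-nF(y)|\le C(n/L+\log n).
\]
By Lemma \ref{lem:var}, both $am(X_s)$ and $y$ converge to $y_0$ in probability. By \eqref{eq:deriv}, so does $F(y)-F(y_0)$ to zero. Let $c'$ be the constant $c$ of Lemma \ref{lem:stable}, and put
\[
\Omega'=\{\sigma\in\Omega_0:f_s(\sigma)\le e^{nF(y_0)+c'n/2}\}.
\]
Markov's inequality gives $\PP(X_s\in\Omega')\ge1-C/L-o(1)$. For $t\ge s$, Lemma \ref{lem:stable} and \eqref{eq:exit} give
\[
\PP(X_s\in\Omega',X_t\notin\Omega_0)\le e^{nF(y_0)+c'n/2}\,t\,\cE(\one_{\Omega_0})\le te^{-c'n/2}.
\]
Take $c=c'/4$, and let $n\to\infty$ and then $L\to\infty$.
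\end{proof}

We also use the known equilibrium transition on the random $d$-regular graph \cite{GSVY,CGGRSV}. In probability, $\pi(|m-m^0|\le\varepsilon)$ tends to one for every $\varepsilon>0$ if $\beta<\beta_c$, and it tends to zero for all sufficiently small $\varepsilon$ if $\beta>\beta_c$. Taking $r$ small, we have $\pi(\Omega_0)\to1$ for $\beta<\beta_c$ and $\pi(\Omega_0)\to0$ for $\beta_c<\beta<\beta_h$.

\begin{corollary}\label{cor:uniform}
Let $G$ be a random $d$-regular graph with $d\ge d_0$, and let $0<\beta\le c_0/\sqrt d$ with $\beta\notin\mathcal B$. Let $X_0$ be uniformly distributed, and put $\mathrm d(t)=\|\PP(X_t\in\cdot)-\pi\|_{\rm TV}$. The following statements hold in probability over $G$.
\begin{itemize}
\item[(a)] If $\beta<\beta_c$, then $\mathrm d(C\log n)\to0$.
\item[(b)] If $\beta_c<\beta<\beta_h$, then $\mathrm d(e^{cn})\to1$.
\item[(c)] If $\beta>\beta_h$, then $\mathrm d(c\log n)\to1$, and for each $\gamma>0$ there is $C$ such that $\mathrm d(t)\le n^{-\gamma}$ for all $t\ge C\log n$. The upper bound holds for every initial law that is invariant under permutations of the colours.
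\end{itemize}
\end{corollary}
\begin{proof}
For $\beta<\beta_h$, Theorem \ref{thm:main} and Lemma \ref{lem:trap} show that the law of $X_t$ is within $o(1)$ of $\pi_0$ for $C\log n\le t\le e^{cn}$. Parts (a) and (b) follow from the limits of $\pi(\Omega_0)$.

For $\beta>\beta_h$ the only phases are $\Omega_1,\dots,\Omega_q$, and a symmetric initial law gives them equal probabilities at all times. By Theorem \ref{thm:main} with exponent $\gamma+1$, the law of $X_t$ is then within $O(n^{-\gamma-1})$ of $q^{-1}\sum_i\pi_i$ for $t\ge C\log n$. This applies in particular to the initial law $\pi$, which proves the upper bound. It also shows that $\pi$ is concentrated on the ordered phases, where $m$ is bounded away from $m^0$. By Lemma \ref{lem:var}, $m(X_t)\to m^0$ in probability at $t=c\log n$ for any $c<1/(2b)$. This proves the lower bound.
\end{proof}

\end{document}
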